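\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem*{corollary}{Corollary}
\numberwithin{equation}{section}

\title[Scattering rigidity with trapped geodesics]{Scattering rigidity for analytic manifolds with trapped geodesics and a possible magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a compact real-analytic Riemannian manifold, and suppose that each component of its boundary has one tangent geodesic that leaves $M$. We prove that the scattering relation determines $M$ among all analytic manifolds, unless every geodesic, prolonged analytically, refocuses perfectly after one and the same time. Nothing else is assumed about trapped geodesics or conjugate points, and travel times are not used. We also prove that every analytic manifold with strictly convex boundary is scattering rigid in the analytic category, without exception. There are magnetic versions above Ma\~n\'e's critical value. Examples show that the exceptions occur and that, below the critical value, rigidity can fail even without trapping.
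\end{abstract}

\maketitle

\section{An introduction with a statement of the results}

\subsection{Magnetic systems and scattering data}
Throughout, $M$ is a compact connected manifold of dimension $n\geq2$ with nonempty boundary, carrying a Riemannian metric $g$ and a closed $2$-form $\Omega$. We call $(M,\p M,g,\Omega)$, or just $M$, a \emph{magnetic system}, and we call it \emph{Riemannian} if $\Omega=0$. Its \emph{geodesics} are the unit speed solutions of
\[
\nabla_{\gamma'}\gamma'=Y\gamma',\qquad \langle Yv,w\rangle=\Omega(v,w).
\]
We write $\gamma_v$ for the geodesic with initial vector $v$, $\Phi^t$ for the flow on $SM$, and $X$ for its generator. The unit vectors based on the boundary form $\p SM$, and those tangent to the boundary form $S\p M$.

The system is \emph{analytic} if $M$ is a domain with real-analytic boundary in an open real-analytic manifold $M'$ to which $g$ and $\Omega$ extend analytically. We take $M'$ to be the union of $M$ and a two-sided collar on which the Riemannian normal exponential map $\exp_\nu$ is a diffeomorphism. On the collar, $\rho$ is the signed distance to $\p M$, positive in $M$. If two systems have the same boundary and induce the same metric on it, then
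\[
\phi_0=\exp_{\nu_2}\circ\exp_{\nu_1}^{-1}
\]
is an analytic diffeomorphism of collars. We use its differential to identify $\p SM_1$ with $\p SM_2$.

\begin{definition}
The {\bf scattering relation} $\Sigma$ consists of the pairs $(v,w)\in\p SM\times\p SM$ such that $w=\Phi^t(v)$ for some $t\geq0$ with $\gamma_v([0,t])\subset M$. Two systems with a common boundary have the {\bf same scattering data} if they induce the same metric and the same $2$-form on it and $\Sigma_1=\Sigma_2$. They are {\bf equivalent} if there is a diffeomorphism $\phi:M_1\to M_2$ with $\phi^*g_2=g_1$, $\phi^*\Omega_2=\Omega_1$ and $\phi|_{\p M}=id$.
\end{definition}

A \emph{chord} is a geodesic segment of positive length that meets $\p M$ exactly at its two endpoints, transversally, and otherwise lies in the interior. Its length is its \emph{travel time}. Travel times are not part of the scattering data. The scattering rigidity problem asks whether the data nevertheless determine the system up to equivalence.

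The problem grew out of Michel's conjecture \cite{Mi} that a simple manifold is determined by the distances between its boundary points. Pestov and Uhlmann \cite{PU} proved the conjecture for surfaces, and Wen \cite{W} showed that simple surfaces are scattering rigid. Simple magnetic systems were treated in \cite{DPSU}. In dimension at least three, Stefanov, Uhlmann and Vasy \cite{SUV} recover a smooth metric from scattering data and travel times when there is a strictly convex foliation.

For analytic metrics one hopes to need no geometric hypothesis. Following \cite{LSU,SU}, Vargo \cite{V} recovered a non-trapping analytic metric from scattering data and travel times, under a condition on conjugate points along geodesics tangent to the boundary. Herreros and Vargo \cite{HV} added a magnetic field and dispensed with travel times. They assume non-trapping, a condition $\hat A$ that descends from Vargo's, and a condition $\hat B$ recalled below. They ask whether $\hat B$ is needed.

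Trapped geodesics have been a serious obstacle. Results that allow them concern special manifolds \cite{C2,CH} or hyperbolic trapped sets \cite{G}. The result closest to ours is due to Guedes Bonthonneau, Guillarmou and J\'ez\'equel \cite{BGJ}. Using analytic microlocal analysis, they prove that two analytic Riemannian manifolds with the same scattering data are isometric if both have strictly convex boundary, no conjugate points and a hyperbolic trapped set.

Here the trapped set is arbitrary. It may have positive measure, and open subsets of $M$ may be hard to reach from the boundary. We show that in the Riemannian case only two things can go wrong.

\begin{definition}
A component of $\p M$ is a {\bf trapped caustic} if every geodesic tangent to it stays in $M$ for all time.
\end{definition}

\begin{definition}
For $v\in SM$ let $R_v(t)$ be the matrix of $R(\,\cdot\,,\gamma_v')\gamma_v'$ in a parallel orthonormal frame normal to $\gamma_v$. An analytic Riemannian manifold is {\bf refocusing} if there is $T>0$ such that, for every $v\in SM$, the function $R_v$ extends analytically to all of $\R$ and every solution of $J''+R_vJ=0$ with $J(0)=0$ has $J(T)=0$.
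\end{definition}

The models are domains in closed analytic manifolds all of whose geodesics are closed with a common period \cite{Be}. One geodesic is enough to rule the property out, for instance a trapped ray without conjugate points.

\begin{theorem}\label{main}
Let $M_1$ and $M_2$ be analytic Riemannian manifolds with the same scattering data, and suppose that no component of $\p M_1$ is a trapped caustic. Then $M_1$ and $M_2$ are equivalent, or both are refocusing.
\end{theorem}

We call $\p M$ \emph{convex} if $X^2\rho\leq0$ on $S\p M$, and \emph{strictly convex} if the inequality is strict. For convex boundaries the exception disappears.

\begin{corollary}
Let $M_1$ be an analytic Riemannian manifold whose boundary is strictly convex, or more generally is convex with no totally geodesic component. Then every analytic Riemannian manifold with the same scattering data is equivalent to $M_1$.
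\end{corollary}

Thus the hypotheses of \cite{BGJ} on conjugate points and on the trapped set can both be deleted, and nothing but analyticity is required of the second manifold.

The magnetic statement needs three more notions. A system is \emph{supercritical} if the lift of $\Omega$ to the universal cover of $M$ has a primitive $\zeta$ with $\sup|\zeta|<1$. This says that unit speed lies above Ma\~n\'e's critical value \cite{CIPP}, and it always holds when $\Omega=0$. A system satisfies \emph{condition $\hat B$} if, for a dense set of chords, no point of the chord is conjugate of order $n-1$ to its final point. The third notion replaces both non-trapping and condition $\hat A$.

\begin{definition}
A vector $v\in S\p M$ {\bf escapes} from $M$ if $\gamma_v$, followed forward or backward in time, leaves $M$ without becoming tangent to $\p M$ again. It may leave at once. For two systems, a component $\Gamma_0$ of $\p M$ satisfies {\bf condition E} if each component of $S\Gamma_0$ contains a vector that escapes from both systems in the same direction of time.
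\end{definition}

For $n\geq3$ the bundle $S\Gamma_0$ is connected. If the data agree and a single tangent geodesic leaves both systems in the same direction of time, its last tangency then provides a component satisfying E. For Riemannian systems of any dimension it suffices that one tangent geodesic leave $M_1$, by Lemma \ref{onesided}.

\begin{theorem}\label{magnetic}
Let $M_1$ and $M_2$ be supercritical analytic magnetic systems with the same scattering data, and suppose that some component of $\p M$ satisfies condition E. They are equivalent in each of the following cases:
\begin{itemize}
\item[(a)] both satisfy condition $\hat B$;
\item[(b)] both have convex boundary;
\item[(c)] chords with the same initial vector have the same travel time.
\end{itemize}
\end{theorem}

The next theorem shows that the restrictions are real. Its last part answers the question of \cite{HV}: condition $\hat B$ cannot be dropped from their theorem.

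\begin{theorem}\label{examples}
There are inequivalent analytic systems $M_1,M_2$ with the same scattering data of each of the following kinds.
\begin{itemize}
\item[(i)] They are Riemannian and have no trapped caustic.
\item[(ii)] They are Riemannian with equal travel times, and $M_1$ is not refocusing.
\item[(iii)] They have equal travel times and satisfy condition E, and their fields have primitives of norm less than any prescribed number greater than $1$.
\item[(iv)] They are non-trapping magnetic surfaces satisfying condition $\hat A$.
\end{itemize}
\end{theorem}

We make no claim about smooth metrics, for which the conjectures mentioned above are not addressed here. Nor do we decide which manifolds with a trapped caustic are rigid.

The proofs begin at the boundary.

\begin{theorem}\label{boundary}
Let $M_1$ and $M_2$ be analytic systems with the same scattering data.
\begin{itemize}
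\item[(a)] Near any component of $\p M$ that satisfies condition E, the map $\phi_0$ preserves the metric and the magnetic field.
\item[(b)] If both systems are Riemannian and no component of $\p M_1$ is a trapped caustic, then $\phi_0$ is an isometry near all of $\p M$.
\end{itemize}
\end{theorem}

At a concave point, \cite{SU,HV} differentiate an eikonal equation, and this is where they must exclude conjugate points. We use instead that the exit map has a fold at a tangent vector, as in Melrose's theory of glancing hypersurfaces \cite{Me}. The fold reveals the scattering of short geodesics \emph{outside} $M$, where the boundary looks convex. Michel's comparison argument \cite{Mi}, in the magnetic form of \cite{DPSU,HV}, then applies.

The second step is to extend $\phi_0$. Let $\Gamma$ denote the union of all components of $\p M$ near which $\phi_0$ preserves the metric and the field.

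\begin{theorem}\label{extension}
Let $M_1$ and $M_2$ be analytic systems with the same scattering data, with $M_1$ supercritical and $\Gamma\neq\emptyset$. If chords with the same initial vector over $\Gamma$ have the same travel time, then the systems are equivalent.
\end{theorem}

Analytic continuation of local isometries is classical \cite{My}, and spaces of germs are used in a similar spirit in \cite{LU}. The papers \cite{V,HV} continue $\phi_0$ along every geodesic, which is why they need all geodesics to reach the boundary. We continue it along all paths. A shortest path to a place where the continuation goes wrong is a geodesic issuing from the boundary, so the data see it and the trapped set plays no role. For Theorem \ref{main}, the minimization is modified so that it selects a geodesic along which the two travel times are forced to agree.

\section{Theorem \ref{boundary}: Recovery of the system near the boundary}

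In this section and the next two, $M_1$ and $M_2$ are analytic and have the same scattering data. Replacing $\Omega_i$ by $-\Omega_i$ reverses all geodesics and preserves this assumption. We refer to this as reversing time.

\subsection{Geodesics near a tangent vector}
Put $r=X\rho$, so that $S\p M=\{\rho=r=0\}$. Let $\kappa$ be the restriction of $X^2\rho$ to $S\p M$. It is an analytic function.

\begin{lemma}\label{sign}
Let $v\in S\p M$. There is $\eta>0$ with the following properties.
\begin{itemize}
\item[(i)] If $\kappa\geq0$ near $v$, then $\rho(\gamma_v(t))\geq0$ for $|t|\leq\eta$. Moreover $\rho(\gamma_u(t))>0$ for $0<t\leq\eta$ whenever $u\in\p SM$ is close to $v$ and $r(u)>0$.
\item[(ii)] If $\kappa\leq0$ near $v$, then $\rho(\gamma_v(t))\leq0$ for $|t|\leq\eta$.
\item[(iii)] If $\kappa=0$ near $v$, then $\gamma_v$ stays in $\p M$ for all time.
\end{itemize}
\end{lemma}

\begin{proof}
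Take coordinates $(z,\rho,r)$ on $SM'$ near $v$, with $z\in S\p M$. Then $X^2\rho=\kappa(z)+a\rho+br$ for some smooth functions $a,b$. Along an orbit with $\rho(0)=0$ this is a linear equation for $\rho(t)$, whence
\[
\rho(t)=r(0)\,G(t,0)+\int_0^tG(t,s)\,\kappa(z(s))\,ds .
\]
The Green function satisfies $G(t,s)=(t-s)(1+O(|t-s|))$, uniformly for orbits near $v$. This gives (i) and (ii). In case (iii), $\kappa$ vanishes on a whole component of $S\p M$, and $X$ is tangent to that compact manifold.
\end{proof}

\begin{lemma}\label{chords}
Let $v\in\p SM$. Suppose that in $M_1$ the geodesic $\gamma_v$ runs through the interior until it meets $\p M$ transversally, with final vector $w$. Then the same holds in $M_2$, with the same $w$.
\end{lemma}

\begin{proof}
The only pairs in $\Sigma$ with first entry $v$ are $(v,v)$ and $(v,w)$. So in $M_2$ the geodesic reaches $w$ and leaves there, and any earlier contact with $\p M$ has vector $v$. A return to $v$ would make the orbit periodic inside $M_2$, and then it could not leave.
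\end{proof}

Thus chords come in corresponding pairs, whose travel times we denote by $\ell_1$ and $\ell_2$.

Where $\Omega=d\zeta$, geodesics are the extremals of the action $\int L$, with $L(\dot x)=|\dot x|-\zeta(\dot x)$. Let $\lambda$ be the $1$-form on $SM'$ given at $u$ by $\langle u,d\pi(\cdot)\rangle-\pi^*\zeta$, where $\pi$ is the projection. For a family of geodesic segments with initial vector $u$ and final vector $w$, the first variation of the action $A$ is
\begin{equation}\label{variation}
dA=w^*\lambda-u^*\lambda .
\end{equation}
In particular, for Riemannian systems $\ell_2-\ell_1$ is locally constant on the set of chords.

\subsection{The fold of the exit map}
Suppose that $\kappa(v_0)\neq0$. For $u\in\p SM$ near $v_0$, the function $\rho(\gamma_u(t))/t$ has exactly one small zero $s(u)$. It depends analytically on $u$, and $s=-2r/\kappa+O(r^2)$. Put
\[
\beta(u)=\Phi^{s(u)}(u)\in\p SM .
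\]
The short arc from $u$ to $\beta(u)$ lies inside $M$ if $\kappa(v_0)<0$, and outside $M$ if $\kappa(v_0)>0$. The next lemma shows that the data determine $\beta$ in both cases.

\begin{lemma}\label{fold}
Let $v\in S\p M$ escape from both systems in the same direction of time. Arbitrarily close to $v$ there is $v_0\in S\p M$ such that $\kappa_1(v_0)\kappa_2(v_0)>0$ and $\beta_1=\beta_2$ near $v_0$.
\end{lemma}

\begin{proof}
Reversing time if necessary, assume that $v$ escapes forward.

{\bf Case I}: one of the functions $\kappa_i$, say $\kappa_1$, takes negative values arbitrarily close to $v$.

Leaving $M_2$ is an open condition. So we can choose $v_0$ with $\kappa_1(v_0)<0$ whose geodesic leaves $M_2$ in forward time. By Lemma \ref{sign}(iii) and analyticity we may also arrange that $\kappa_2(v_0)\neq0$. Since $\kappa_1(v_0)<0$, the only pair in $\Sigma$ with first entry $v_0$ is $(v_0,v_0)$. Hence the geodesic leaves $M_2$ with vector $v_0$, which forces $\kappa_2(v_0)<0$. For $u$ near $v_0$ with $r(u)>0$, the chord starting at $u$ in $M_i$ ends at $\beta_i(u)$. So $\beta_1=\beta_2$ on this open set by Lemma \ref{chords}, and near $v_0$ by analyticity.

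{\bf Case II}: $\kappa_1\geq0$ and $\kappa_2\geq0$ near $v$.

By Lemma \ref{sign}(i), $\gamma_v$ does not leave at once. In each $M_i$ it therefore runs through the interior to a transversal exit, at a time $T_i$ and with a common vector $w$. Let $U$ be a small connected neighborhood of $v$ in $\p SM$. For $u\in U$, follow $\gamma_u$ in $M_i'$ until it crosses $\p M$ at a time close to $T_i$, and let $\sigma_i(u)$ be its vector there. The maps $\sigma_i$ are analytic on $U$. If $r(u)>0$, the segment we followed is a chord, by Lemma \ref{sign}(i) for small times and by continuity afterwards. Hence $\sigma_1=\sigma_2$ where $r>0$, and so on all of $U$.

By Lemma \ref{sign}(iii) there is $v_0\in U\cap S\p M$, as close to $v$ as we like, at which both $\kappa_i$ are positive. Two vectors near $v_0$ have the same image under $\sigma_i$ exactly when a short orbit segment in $SM_i'$ joins them. The local fiber of $\sigma_i$ through $u$ is therefore $\{u,\beta_i(u)\}$, and $\beta_1=\beta_2$.
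\end{proof}

\subsection{Proof of Theorem \ref{boundary}(a)}
Let $\Gamma_0$ satisfy condition E. We use $\phi_0$ to regard both systems as living on one collar of $\Gamma_0$, with normal coordinate $\rho$. Put
\[
h=g_1-g_2,\qquad \theta=\int_0^\rho i_{\p_\rho}(\Omega_1-\Omega_2)\,d\rho .
\]
These analytic tensors have no normal components and vanish on $\Gamma_0$. Also $d\theta=\Omega_1-\Omega_2$, because the fields are closed and have the same pullback to $\Gamma_0$. Suppose that $(h,\theta)\neq0$, and let $\rho^k(h_k,\theta_k)$ be the first nonzero term of its expansion in $\rho$. Define
\[
F(v)=\tfrac12h_k(v,v)-\theta_k(v),\qquad v\in S\Gamma_0 .
\]
Comparing $F(v)$ with $F(-v)$ shows that $F$ is not identically zero. It is therefore nonzero on a dense subset of some component of $S\Gamma_0$. By Lemma \ref{fold}, that component contains a vector $v_0$ with $F(v_0)\neq0$ and $\kappa_1(v_0)\kappa_2(v_0)>0$, near which $\beta_1=\beta_2$.

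Near the base point of $v_0$, choose a primitive $\zeta_2$ of $\Omega_2$ that vanishes at this point, and put $\zeta_1=\zeta_2+\theta$. The Lagrangians $L_i$ are then Finsler metrics on a small neighborhood, so their short geodesics minimize action. For unit vectors close to $v_0$,
\begin{equation}\label{difference}
L_1-L_2=\rho^k\big(F(v_0)+o(1)\big).
\end{equation}
Take $u\in\p SM$ near $v_0$, on the side where $s_1(u)$ and $s_2(u)$ are positive. Let $\gamma_i$ be the short arc of the $i$-th system from $u$ to $\beta(u)$. The forms $\lambda_1$ and $\lambda_2$ have the same pullback to $\p SM$, and both actions tend to zero with $r(u)$. So \eqref{variation} gives
\[
\int_{\gamma_1}L_1=\int_{\gamma_2}L_2 .
\]
Both arcs lie strictly on the same side of $\p M$, apart from their endpoints. By \eqref{difference}, $L_1-L_2$ has one strict sign along them, say positive. Then
\[
\int_{\gamma_1}L_1>\int_{\gamma_1}L_2\geq\int_{\gamma_2}L_2 ,
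\]
a contradiction. Hence $h=0$ and $\theta=0$. \qed

\subsection{Proof of Theorem \ref{boundary}(b)}
We first show that, without a field, escape need only be assumed in one manifold.

\begin{lemma}\label{onesided}
Suppose that both systems are Riemannian. If some vector tangent to a component $\Gamma_0$ escapes from $M_1$, then $\Gamma_0$ satisfies condition E.
\end{lemma}

\begin{proof}
Since geodesics are reversible, it is enough to find one vector in $S\Gamma_0$ that escapes forward from both manifolds. Let $v$ escape forward from $M_1$. If it does not leave at once, Lemma \ref{chords} applies. Otherwise, by Lemma \ref{sign}(i), we may move $v$ so that $\kappa_1(v)<0$. Then $(v,v)$ is the only pair in $\Sigma$ with first entry $v$. By Lemma \ref{sign}(iii), $\kappa_2$ does not vanish identically near $v$, and we may assume $\kappa_2(v)\neq0$.

For $u$ near $v$ with $r(u)>0$, the chord in $M_1$ has length $s_1(u)$. The corresponding chord in $M_2$ has length $s_1(u)+c$ for a constant $c\geq0$. The map $\Psi=\Phi_2^c$ is defined near $v$, since $\gamma_v|_{[0,c]}$ is a limit of these chords. For $r(u)\geq0$ we have
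\[
\Phi_2^{s_1(u)}(\Psi(u))=\beta_1(u).
\]
Taking $r=0$ shows that $\Psi$ fixes $S\p M$ pointwise near $v$. It also preserves $X_2$. As $\kappa_2(v)\neq0$, the vector $X_2(v)$ and $T_vS\p M$ span $T_v\p SM$, so $d\Psi$ is the identity on that space. Differentiating the displayed identity in $r$ at $v$ gives
\[
(\p_rs_1)X_2+\p_r=(\p_rs_1)X_1+\p_r .
\]
Here $\p_rs_1\neq0$. Hence $X_1=X_2$ at $v$, and $\kappa_2(v)=\kappa_1(v)<0$.
\end{proof}

Now suppose that $\Gamma\neq\p M$. By hypothesis, some geodesic $\gamma$ tangent to $\p M\setminus\Gamma$ leaves $M_1$. Enlarge both manifolds by an exterior collar of width $s$ along $\Gamma$, and call the results $M_i^s$.

These again have the same scattering data. Indeed, by analyticity a segment joining boundary points of $M_1^s$ is a finite concatenation of segments in the added closed collar and segments of $M_1$ with endpoints on $\p M$. The former are carried over by $\phi_0$, the latter by $\Sigma$, and the roles of $M_1$ and $M_2$ can be exchanged.

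For almost every small $s$, the geodesic $\gamma$ leaves $M_1^s$ and is never tangent to the new part of the boundary. Its last tangency before leaving thus lies on $\p M\setminus\Gamma$, and it is an escaping vector for $M_1^s$. By Lemma \ref{onesided} and part (a), the component containing it belongs to $\Gamma$. This contradiction proves (b). \qed

\section{Theorem \ref{extension}: Construction of the equivalence}

\subsection{The space of germs}
A \emph{local equivalence} is a diffeomorphism between open subsets of $M_1'\sqcup M_2'$ that preserves the metric and the field. It is analytic. Let $\M=M_1\sqcup M_2$, and let $\M^+$ be the compact manifold obtained by adding a closed exterior collar. Fix $\epsilon>0$ smaller than the width of this collar and than the injectivity radius of $M_1'\sqcup M_2'$ at points of $\M^+$.

\begin{lemma}\label{balls}
A germ of a local equivalence sending $x\in\M^+$ to $y\in\M^+$ extends to a local equivalence of $B(x,\epsilon)$ onto $B(y,\epsilon)$. The set of differentials of all such germs is compact.
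\end{lemma}

\begin{proof}
If $\psi$ is the germ, then $\exp_y\circ\, d_x\psi\circ\exp_x^{-1}$ is an analytic diffeomorphism of the two balls which agrees with $\psi$ near $x$. By analyticity it preserves $g$ and $\Omega$. The same formula shows that a limit of such differentials comes from a local equivalence.
\end{proof}

Let $\hat M'$ be the space of germs of local equivalences from $M_1'$ to $M_2'$, with the sheaf topology. It is a Hausdorff analytic manifold. The source and target maps $\pi_i:\hat M'\to M_i'$ are local diffeomorphisms, and they pull back the two systems to the same magnetic system. Put
\[
\hat M=\pi_1^{-1}(M_1)\cap\pi_2^{-1}(M_2).
\]
By Lemma \ref{balls}, each point of $\hat M$ is the center of an $\epsilon$-ball in $\hat M'$ on which both $\pi_i$ are isometries onto $\epsilon$-balls. Consequently a geodesic can be continued for as long as it remains in $\hat M$. Also, paths of bounded length in $\hat M$ that start in a compact set stay in a compact set.

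A point of $\hat M$ is a \emph{contact} if it lies over $\p M_1$ or over $\p M_2$, and is \emph{interior} otherwise. Let $\A$ be the set of germs of $\phi_0$ at points of $\Gamma$, and let $\B$ be the set of all other contacts. The set $\A$ is compact. Germs close to $\A$ are germs of $\phi_0$, so they are contacts only if they lie in $\A$. Hence $\B$ is closed.

\begin{lemma}\label{cover}
If $\Gamma\neq\emptyset$ and no Lipschitz path in $\hat M$ joins $\A$ to $\B$, then the two systems are equivalent.
\end{lemma}

\begin{proof}
Let $N$ be the set of points joined to $\A$ by Lipschitz paths in $\hat M$. Near each of its points, $N$ coincides with both $\pi_1^{-1}(M_1)$ and $\pi_2^{-1}(M_2)$. So it is a manifold with boundary $\A$. By Lemma \ref{balls}, smooth paths in $M_i$ lift to $N$, and therefore $\pi_i:N\to M_i$ is a covering. A point of $\Gamma$ has exactly one preimage, namely the germ of $\phi_0$. Thus both coverings are diffeomorphisms, $\Gamma=\p M$, and $\pi_2\circ\pi_1^{-1}$ is an equivalence.
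\end{proof}

\subsection{Continuation along a chord}
Let $\gamma_1,\gamma_2$ be corresponding chords that start on $\Gamma$ and end at $y\in\p M$ with vector $w_0$. They are the projections of one geodesic that starts on $\A$ and stays in $\hat M$ up to time $\min(\ell_1,\ell_2)$. Let $\psi$ be the germ reached at that time.

\begin{lemma}\label{relay}
\begin{itemize}
\item[(i)] If $\ell_1=\ell_2$ for all nearby chords, then $\psi\in\A$.
\item[(ii)] If $\ell_1<\ell_2$, then $\psi(y)$ is an interior point of $M_2$, and an open set of geodesics from $\psi(y)$ first meet $\p M$ at $y$. In particular $\psi(y)=\gamma_2(\ell_1)$ is conjugate of order $n-1$ to $y$ along $\gamma_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\ell_1\leq\ell_2$ near our chord. Each $w\in\p SM$ close to $w_0$ is the final vector of a nearby pair of chords, and
\begin{equation}\label{shift}
\Phi_2^{\ell_2(w)-\ell_1(w)}(\psi_*w)=w .
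\end{equation}
In case (i) this says that $\psi_*w=w$. So $\psi$ fixes $\p M$ near $y$ and has the same differential as $\phi_0$ there. Being an isometry, it equals $\phi_0$ near $y$. By analyticity the component of $y$ belongs to $\Gamma$, and $\psi\in\A$. In case (ii), let $w$ vary in the fiber over $y$.
\end{proof}

The next lemma handles geodesics that graze the boundary.

\begin{lemma}\label{crossing}
Let $\hat\gamma:[0,T]\to\hat M$ be a geodesic that meets both $\A$ and $\B$, and that lies outside $\hat M$ at times arbitrarily close to $T$ beyond it. Then there are pairs of corresponding chords with $\ell_1\neq\ell_2$ and with an endpoint on $\Gamma$, one member of which has a tangent vector arbitrarily close to a tangent vector of $\pi_1\hat\gamma$ or $\pi_2\hat\gamma$. If $\hat\gamma(T)\in\B$, these chords start on $\Gamma$.
\end{lemma}

\begin{proof}
The point $\hat\gamma(T)$ is a contact. Of the sets $\A$ and $\B$, let $C_1$ be the one containing it and let $C_0$ be the other. Let $t_0<T$ be the last time at which $\hat\gamma\in C_0$. Choose $t_1>t_0$ so that $\hat\gamma$ is interior on $(t_0,t_1]$. Choose $T'>T$ so that $\hat\gamma(T')\notin\hat M$ and $\hat\gamma$ avoids $C_0$ on $[t_1,T']$.

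Arbitrarily close to $\hat\gamma$ there is an open set of geodesics that lie outside $\hat M$ at time $t_0$. For each of them, the maximal interior segment containing time $t_1$ starts on $C_0$ and ends on $C_1$. The geodesics that become tangent to $\p M_1$ or $\p M_2$ have measure zero, so we may choose one that does not.

Suppose that $C_0=\A$. At least one projection of the chosen segment is a chord starting on $\Gamma$, and the other is an initial part of the corresponding chord. The segment ends on $\B$. By Lemma \ref{relay}(i), there are arbitrarily close pairs with $\ell_1\neq\ell_2$. If $C_1=\A$, reverse time.
\end{proof}

\subsection{Proof of Theorem \ref{extension}}
By Lemma \ref{cover}, it suffices to derive a contradiction from a path in $\hat M$ joining some $p\in\A$ to $\B$. Project such paths to $M_1$ and lift them to the universal cover from a fixed lift of $\pi_1(p)$. This defines their action with respect to a primitive $\zeta$ with $\sup|\zeta|<1$. The action is at least $1-\sup|\zeta|$ times the length. By the Arzel\`a--Ascoli theorem and lower semicontinuity, there is a path of least action from $p$ to $\B$. It meets $\B$ only at its endpoint $q$. After its last contact with $\A$ it is interior, so this final part is a geodesic $\hat\gamma$. Let $w$ be its final vector.

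Let $H$ be a hypersurface through $q$ that lies over $\p M_1$ or $\p M_2$. The covector $\langle w,\cdot\rangle-\zeta$ vanishes on $T_qH$. Otherwise we could lower the action by moving the endpoint along $H$. The varied path would meet $\B$ at or before its endpoint, and stopping it there would not increase its action. The same covector is positive on $w$. Hence $w$ is transversal to $H$, and $\hat\gamma$ leaves $\hat M$ at $q$. Lemma \ref{crossing} now produces chords starting on $\Gamma$ with $\ell_1\neq\ell_2$, contrary to hypothesis. \qed

\subsection{Proof of Theorem \ref{magnetic} and of the Corollary}
Theorem \ref{boundary}(a) gives $\Gamma\neq\emptyset$. By Theorem \ref{extension}, it remains to exclude a pair of chords starting on $\Gamma$ with, say, $\ell_1<\ell_2$. In case (c) there is nothing to prove. In case (a), the inequality persists on an open set of chords, and Lemma \ref{relay}(ii) contradicts condition $\hat B$.

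In case (b), put $x=\psi(y)$. By Lemma \ref{sign}(ii), a geodesic from $x$ that reaches $\p M_2$ does so transversally. So the set $D\subset S_xM_2$ of directions that reach the boundary is open, and the exit time and exit vector are analytic on $D$. By Lemma \ref{relay}(ii), the exit point equals $y$ on some component $D_0$ of $D$.

Lifted to the universal cover, the corresponding segments have fixed endpoints. Their action is constant by \eqref{variation}, so their lengths are bounded. It follows that $D_0$ is closed, and hence $D_0=S_xM_2$. The exit vector then defines a continuous and locally injective map $S_xM_2\to S_yM_2$. By invariance of domain it is onto. This is absurd, since exit vectors point outward. Theorem \ref{magnetic} is proved.

In the Corollary, each component of $\p M_1$ has a vector with $\kappa_1<0$. By Theorem \ref{boundary}(b), $\phi_0$ is an isometry of collars. So $\p M_2$ is convex and condition E holds, and Theorem \ref{magnetic}(b) applies. \qed

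\section{Theorem \ref{main}: Doing without the travel times}

Both systems are now Riemannian, and $\Gamma=\p M$ by Theorem \ref{boundary}(b). For points or unit vectors over $\M^+$, write $x\sim y$ if some local isometry carries $x$ to $y$. By Lemma \ref{balls} this equivalence relation is closed, and $v\sim w$ implies $\Phi^sv\sim\Phi^sw$ for $|s|<\epsilon$, as long as these vectors lie over $\M^+$. The proof divides according to whether the exterior collar contains any new geometry.

\subsection{Case I: every point of $\M^+$ is equivalent to a point of $\M$}
If $\ell_1=\ell_2$ for all chords, Theorem \ref{extension} shows that the manifolds are equivalent. Assume then that $\ell_2-\ell_1=T>0$ for some chord, after renumbering if necessary. We show that both manifolds are refocusing.

Given $v\in S\M$, flow for time $\epsilon/2$, return to $S\M$ by the differential of a local isometry, and repeat. Do the same in negative time. The curvature matrices along the successive arcs fit together into an analytic extension of $R_v$ to $\R$. Any finite number of these steps can be applied, with the same isometries, to all vectors near $v$. So $R_v(t)$ is jointly analytic in $(v,t)$. The same is then true of the matrix solution $J_v(t)$ of
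\[
J''+R_vJ=0,\qquad J(0)=0,\quad J'(0)=I .
\]

Since $\ell_2-\ell_1$ is locally constant, \eqref{shift} says that $\Phi_2^T\circ\psi_*=\phi_{0*}$ on an open subset of $\p SM$ transversal to the flow. Both sides intertwine the geodesic flows, because $\psi$ and $\phi_0$ are isometries near $y$. So they agree on an open subset of $SM_1'$. Thus, on an open subset of $SM_2$, the map $\Phi_2^T$ is the differential of the isometry $\phi_0\circ\psi^{-1}$. In particular it sends fibers to fibers, so $J_v(T)=0$ there.

By analyticity, $J_v(T)=0$ on the connected manifold $SM_2$. The collars are isometric, so $J_v(T)=0$ on an open subset of $SM_1$, and therefore on all of it.

\subsection{Case II: some point $z\in\M^+$ is equivalent to no point of $\M$}
We show that the manifolds are equivalent. The idea is that travel times can differ only on geodesics whose prolongations remain forever in the geometry of $\M$, whereas a geodesic aimed at $z$ does not remain there.

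Call $v\in S\M$ \emph{confined} if there is a family $(v_t)_{t\in\R}$ in $S\M$ such that
\[
v_0\sim v,\qquad \Phi^s(v_t)\sim v_{t+s}\quad\text{for all $t$ and all }|s|\leq\epsilon/2 .
\]
The families satisfying the second condition form a closed subset of the compact space $(S\M)^{\R}$. Hence the set of confined vectors is closed. It is invariant under $\sim$ and along geodesic segments in $\M$.

\begin{lemma}\label{confined}
If two corresponding chords have different lengths, then all their tangent vectors are confined. Consequently, a geodesic in $\hat M$ that leaves $\hat M$ and whose projected tangent vectors are not confined cannot meet both $\A$ and $\B$.
\end{lemma}

\begin{proof}
Say $\ell_1<\ell_2$. The germs $\psi$ and $\phi_0$ give
\[
\gamma_2'(\ell_1)\sim\gamma_1'(\ell_1)\sim\gamma_2'(\ell_2).
\]
Repeating $\gamma_2'|_{[\ell_1,\ell_2)}$ periodically gives a family as in the definition. Invariance then shows that all tangent vectors of both chords are confined. The second statement follows from Lemma \ref{crossing}, since the set of confined vectors is closed.
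\end{proof}

A \emph{chain} is a finite sequence of piecewise smooth curves in $\M^+$, each starting at a point equivalent to the endpoint of the preceding one. Let $\delta(x)$ be the infimum of the lengths of chains from $x$ to $z$, where curves of length zero are allowed. It is finite, because the $M_i$ are connected and their boundary points are equivalent. It is invariant under $\sim$, and it changes along any curve in $\M^+$ by at most the length of the curve.

A chain of length less than $\epsilon$ starting at $x\in\M$ can be replaced by a single curve of the same length in $B(x,\epsilon)$, which starts at $x$ and ends at a point equivalent to the end of the chain. To see this, use Lemma \ref{balls} to move the last curve to the end of the preceding one, join the two, and repeat.

It follows that $\delta>0$ on $\M$. Indeed, if $\delta(x)=0$, then points equivalent to $z$ converge to $x$, and so $x\sim z$. Fix $a$ with $0<a<\min(\epsilon/2,\min_\M\delta)$. Applying the replacement to the initial part of length $a$ of an almost optimal chain gives
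\[
\delta(x)=a+\min_{d(x,x')\leq a}\delta(x'),\qquad x\in\M .
\]
Therefore each $x\in\M$ carries a unit vector $v$ such that $\delta(\gamma_v(t))=\delta(x)-t$ for $0\leq t\leq a$. Call such a vector \emph{descending}. This property is invariant under $\sim$.

\begin{lemma}\label{descending}
Let $v$ be descending, let $0<t\leq a$, and let $w\in S\M$ satisfy $w\sim\Phi^tv$. Then $w$ is descending. Descending vectors are not confined.
\end{lemma}

\begin{proof}
The function $\delta$ decreases at unit rate along $\gamma_w|_{[-t,0]}$. Let $w'$ be a descending vector at the base point of $w$, and continue this arc by $\gamma_{w'}|_{[0,a]}$. Along the resulting curve $\delta$ drops by the full length. So the curve cannot be shortened, it has no corner, and $w=w'$. If $v$ were confined, all the vectors $v_{ja}$ with $j\geq0$ would be descending, and $\delta$ would eventually become negative.
\end{proof}

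By Lemma \ref{cover}, it now suffices to derive a contradiction from a path in $\hat M$ joining $\A$ to $\B$. Regard $\delta$ as a function near $\hat M$ by means of $\pi_1$. Among all such paths $c$, with endpoint $q\in\B$, minimize
\[
\mathcal F(c)=\operatorname{length}(c)+\delta(q).
\]
A minimizer exists by compactness. Stopping a path early does not increase $\mathcal F$, and starting it late decreases $\mathcal F$. So we may assume that $c$ is interior except at its endpoints, and then it is a geodesic.

Let $\sigma$ be the geodesic from $q$ in a descending direction. By Lemma \ref{descending}, its tangent vectors are descending for as long as it stays in $\hat M$. It therefore leaves $\hat M$ at some time $T\geq0$, and $\delta$ decreases along it at unit rate up to time $T+a$. Since $\sigma$ starts on $\B$ and is not confined, Lemma \ref{confined} shows that $\sigma([0,T])$ avoids $\A$. Choose $T'>T$ so close to $T$ that $\sigma([0,T'])$ still avoids $\A$, and such that $e=\sigma(T')\notin\hat M$.

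Suppose first that $c$ and $\sigma$ join at $q$ without a corner. Together they form a geodesic that is not confined, leaves $\hat M$, and meets both $\A$ and $\B$. This contradicts Lemma \ref{confined}.

So there is a corner at $q$. Cut it off inside a small ball that is disjoint from $\A$. This gives a path $c'$ in $\hat M'$, from the initial point of $c$ to $e$, with
\[
\operatorname{length}(c')+\delta(e)<\operatorname{length}(c)+T'+\delta(e)=\mathcal F(c).
\]
The path $c'$ is interior just after its start, never returns to $\A$, and ends outside $\hat M$. Its first contact after the start thus lies in $\B$. Stopping there gives an admissible path on which $\mathcal F$ is at most $\operatorname{length}(c')+\delta(e)$. This contradicts the minimality of $c$, and completes the proof of Theorem \ref{main}. \qed

\section{Theorem \ref{examples}: About the necessity of the hypotheses}

\subsection{Refocusing}
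The first example is a variant of one in \cite{HV}. Let $O\subset S^n$ be a non-convex open ball with analytic boundary, whose closure lies in an open hemisphere. It projects injectively to $\R P^n$. Put $M_1=S^n\setminus O$ and $M_2=\R P^n\setminus O$.

A great circle meets $\overline O$ only within an open half circle. Its contacts with $\p O$ therefore occur in the same cyclic order as on the corresponding projective line, and the scattering data agree. Since $O$ is not convex, some tangent geodesic enters it, so the boundary is not a trapped caustic. The volumes differ. This proves (i).

\subsection{Trapped caustics}
The second example is an analytic form of the familiar deformation of surfaces of revolution; compare \cite{Be,C1,CK}. On $[-1,1]\times S^1$ let
\[
g_b=(1+bu)^2du^2+f(u)^2d\theta^2,\qquad f(u)=2-u^2,\quad 0\leq b<1 .
\]
A geodesic that meets the boundary has Clairaut constant $p$ with $|p|\leq1$. In passing from one boundary circle to the other, its change of angle and its length are
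\[
\int_{-1}^1\frac{p\,(1+bu)\,du}{f\sqrt{f^2-p^2}}\qquad\text{and}\qquad\int_{-1}^1\frac{f\,(1+bu)\,du}{\sqrt{f^2-p^2}} .
\]
As $f$ is even, neither depends on $b$. So the scattering data and travel times agree for all $b$. The geodesic curvature of the boundary does depend on $b$, so the metrics are inequivalent.

For $b=0$ the curvature along a meridian is $2/(2-u^2)$, which has no analytic extension to $\R$. Thus $g_0$ is not refocusing, and (ii) follows. Here the geodesics tangent to the boundary oscillate forever between the two circles.

\subsection{The critical value}
Let $M_l=\mathbb T^2\times[0,l]$ be flat, with coordinates $(x,z)$ on the torus and $y\in[0,l]$, and let $\Omega=dx\wedge dy$. The primitive $(l/2-y)\,dx$ has norm at most $l/2$. The geodesics project to circles of radius at most $1$ in the $(x,y)$-plane.

If $l>2$, no geodesic meets both boundary components. The scattering data and travel times are then independent of $l$, although the volume is not. Tangent vectors whose circles lie outside $M_l$ leave at once, so condition E holds. Taking two values of $l$ slightly greater than $2$ proves (iii).

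\subsection{A non-trapping magnetic example}
The last example uses the drift of a charge in crossed electric and magnetic fields. Put $E=1/100$, and on $(\R/40\mathbb Z)\times(-20,20)$ let
\[
g=(1+2Ey)(dx^2+dy^2),\qquad \Omega=dy\wedge dx .
\]
By Maupertuis' principle, the geodesics are reparametrizations of the solutions of $\ddot x=\dot y$, $\ddot y=E-\dot x$ with $\dot x^2+\dot y^2=1+2Ey$. These are the trochoids
\[
x=x_0+Et+R\sin t,\qquad y=y_0+R\cos t,\qquad R^2=1-E^2+2Ey_0 .
\]
Those that meet $\{|y|\leq10\}$ have $0<R<1.2$. Every one of them is invariant under translation in $x$ by $\tau=2\pi E$.

Let $f(x)=-10+12\cos^{2m}(\pi x/40)$, with $m$ so large that $f<-9$ unless $|x|<1$ modulo $40$. Put
\[
M_b=\{f(x)\leq y\leq-f(x-b)\}.
\]
This is an analytic annulus, with a finger rising to $y=2$ at $x=0$ and a finger descending to $y=-2$ at $x=b$. We compare $b=10$ with $b=10+\tau$. The lower boundaries are identified by the identity, and the upper ones by the translation.

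Both systems are non-trapping. Indeed, $x(t)\to\pm\infty$ as $t\to\pm\infty$. A trochoid with $y_0\leq0$ stays below $y=2$ and must enter the lower finger. One with $y_0\geq0$ must enter the upper finger.

The scattering data agree. This is clear for trochoids that stay in $\{y>2\}$ or in $\{y<-2\}$, since they interact with only one boundary component. Any other trochoid stays in $\{|y|<5\}$. It can therefore meet the boundary or leave $M_b$ only over the windows $|x|<1$ and $|x-b|<1$, taken modulo $40$. Since $x(t)$ never falls back by more than $2.4$, it passes these windows one after another without returning to an earlier one. Increasing $b$ by $\tau$ delays each passage through the upper finger by $2\pi$ and translates it by $\tau$. It leaves the passages through the lower finger unchanged. Under our identification, the ordered list of boundary contacts is thus the same, and so is the set of consecutive contacts that are joined inside the annulus.

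The systems are not equivalent. An equivalence would be an isometry fixing the lower boundary pointwise, and hence would be the identity map of the ambient cylinder on $M_{10}$. But the two domains differ.

Finally, condition $\hat A$ of \cite{HV} asks, for each boundary component, for a vector whose geodesic meets no boundary point conjugate to its base point before leaving. The trochoid whose top touches the lowest point of the lower boundary leaves at once, so it qualifies. The upper boundary is similar. This proves (iv). \qed

\end{document}
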